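\documentclass[11pt,a4paper]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mathpazo}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{defi}[theorem]{Definition}
\newcommand{\LCS}{\mathsf{LCS}}
\newcommand{\OPT}{\mathsf{OPT}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\gain}{gain}
\DeclareMathOperator{\df}{def}

\title{\textbf{Approximation Schemes for Center and Nearest Neighbors in the Ulam Metric}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Given $n$ permutations of length $L$, the \emph{discrete center} problem asks for the one whose largest Ulam distance to the others is smallest. Fischer, Goldenberg, Habib and Karthik C.\ S.\ proved that comparing all pairs is conditionally optimal for exact algorithms. The known approximation scheme also compares all pairs. We show that this can be avoided at every fixed accuracy.
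\begin{description}
\item[Center:] For every $\eps>0$ there is $\delta>0$ such that the discrete center, the diameter and the closest pair can be $(1+\eps)$-approximated in time $O(n^{2-\delta}L^{1+\eps})$.
\item[Nearest Neighbors:] After near-linear preprocessing, $(1+\eps)$-approximate nearest and furthest neighbors can be found in time $O(n^{1-\delta}L^{1+\eps})$. With query time $n^{\eps}L^{O(1)}$ we obtain approximation $O(\eps^{-2})$ for near neighbor search. The best previous approximation with polynomial space and sublinear query time was $O(\log\log L)$, due to Andoni, Indyk and Krauthgamer [SODA '09].
\end{description}
The approximation schemes rest on a structure theorem. On any data set, the Ulam distance lies between two bilinear forms of bounded weight, and for every query these forms are close on average over the data.
\end{abstract}

\section{Introduction}
Consider an archive $X\subseteq\mathcal S_L$ of $n$ rankings of the same $L$ items. Which ranking represents the archive best? Which is most similar to a new ranking? The first question is one of rank aggregation, and the second is nearest neighbor search. We study both under the \emph{Ulam distance} $d_U$, the least number of items that must be moved to obtain one ranking from another. Up to a factor of two this is the edit distance between permutations, and it is a standard test case for algorithms that have to cope with misalignment.

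Much is now known about the hardness of aggregation in this metric. Fischer, Goldenberg, Habib and Karthik C.\ S.~\cite{FGHK25} proved that the median problem is NP-hard when any permutation may be output. In that setting both median and center are NP-hard to approximate within $35/34-\eps$~\cite{ACC26}, and the median has a $1.968$-approximation~\cite{CDN26}. The \emph{discrete} problems, in which the output must belong to $X$, can be solved in time $\widetilde O(n^2L)$, and \cite{FGHK25} gives matching conditional lower bounds. We ask whether the factor $n^2$ survives approximation.

\subsection{Question 1: Subquadratic Approximation of the Discrete Ulam Center?}
For the discrete median it does not, because sampling gives a $(1+\eps)$-approximation from $\widetilde O_\eps(n)$ distance computations in any metric~\cite{Ind99}. The center is harder, since a single far permutation can disqualify a candidate. Abboud, Bateni, Cohen-Addad, Karthik C.\ S.\ and Seddighin~\cite{ABC23} asked how fast it can be solved or approximated. They showed that the Hitting Set Conjecture rules out exact algorithms with running time $n^{2-\Omega(1)}L^{O(1)}$, and they gave a $(1+\eps)$-approximation in time $\widetilde O_\eps(nL+n^2\sqrt L)$. Their algorithm makes each comparison cheaper but still performs all of them. To our knowledge, nothing better than the trivial factor $2$ was known in time $n^{2-\Omega(1)}L^{O(1)}$.

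\begin{theorem}\label{thm:center}
For every $\eps>0$ there is $\delta>0$ such that the discrete center, the diameter and the closest pair of $n$ permutations of length $L$ in the Ulam metric can be $(1+\eps)$-approximated, with high probability, in time $O(n^{2-\delta}L^{1+\eps})$.
\end{theorem}

Our $\delta$ is extremely small and we do not estimate it. The theorem improves on earlier algorithms when $L$ is at most a small power of $n$, and in particular whenever $L=n^{o(1)}$. For long permutations the bound of~\cite{ABC23} remains better.

\subsection{Question 2: Nearest Neighbor Search in the Ulam Metric?}
In Hamming space, hashing finds $(1+\eps)$-approximate nearest neighbors in sublinear time~\cite{IM98}. The Ulam metric embeds into $\ell_1$ with distortion $O(\log L)$~\cite{CK06}. However, embeddings into $\ell_1$, and even sketches of constant size, must lose a factor $\Omega(\log L/\log\log L)$~\cite{AK10}. Andoni, Indyk and Krauthgamer~\cite{AIK09} avoided this barrier by using product metrics, and obtained approximation $O_\eps(\log\log L)$ with polynomial space and query time $n^\eps L^{O(1)}$. We know of no published constant approximation with polynomial space and query time $n^{1-\Omega(1)}L^{O(1)}$. We show that every constant above $1$ is achievable.

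\begin{theorem}\label{thm:ann}
For every $\eps>0$ there is $\delta>0$ and a randomized data structure for $n$ permutations of length $L$, with preprocessing time and space $O(nL+n^{1+\eps})$, that has the following guarantee. Given $q\in\mathcal S_L$, it returns a $(1+\eps)$-approximate nearest neighbor and a $(1+\eps)$-approximate furthest neighbor of $q$ in time $O(n^{1-\delta}L^{1+\eps})$. Each fixed query is answered correctly with high probability.
\end{theorem}

The order of the quantifiers is best possible. Hamming space embeds isometrically into the Ulam metric, so under SETH $\delta$ must tend to $0$ with $\eps$~\cite{Rub18}. A separate and shorter argument removes the factor $\log\log L$ in the regime of~\cite{AIK09}.

\begin{theorem}\label{thm:constant}
For every $\eps\in(0,1)$ and radius $r\ge1$ there is a randomized data structure with polynomial preprocessing time, space $n^{1+\eps}L^{O(1)}$ and query time $n^\eps L^{O(1)}$ that has the following guarantee. If a data point is within Ulam distance $r$ of the query, then with high probability it returns one within distance $O(r/\eps^2)$. The implied constants are absolute.
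\end{theorem}

\section{Proof Overview}

\subsection{Search from Bilinear Bounds}
Hashing works in Hamming space because the distance is a sum of products $a_j(x)b_j(q)$ with small total weight. For the Ulam distance we prove a weaker statement that is still sufficient. Given a data set $X$, we construct two such sums, a lower bound and an upper bound. Both are valid for \emph{every} query $q$ and \emph{every} $x\in X$. For every $q$, their difference is small \emph{on average} over $x$ and our coins.

Thus, if $x^*$ is noticeably closer to $q$ than a typical point, then its lower bound is noticeably below the average lower bound. This lets us halve $X$ so that the query guesses the half containing $x^*$ with probability $1/2+\Omega_\eps(1)$. We then recurse with new bounds for each half. Rebuilding the partition at each node is the paradigm of data-dependent hashing~\cite{AR15,ANN18}.

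\subsection{Strings with Few Increasing Subsequences}
Call a quantity \emph{tame} if it has such bounds at every accuracy. Suppose first that $x$ and $q$ are unions of a constant number of increasing subsequences. Their longest common subsequence is then a longest chain in a poset of constant width. We approximate its length by a constant number of gradient steps, each of which needs only a crude fractional packing of violated antichains. We build the packing from entrywise operations and from averages over intervals. Here we compare positions with quantiles of the data, as in algorithms for dominance counting~\cite{Mat91}.

The difficulty is that the intervals depend on just one of the two strings, and may have any of logarithmically many scales. Section~\ref{sec:avg} shows that such averages are nevertheless tame. It combines weak regularity~\cite{FK99}, in a version with randomly sampled references~\cite{Ish06}, with the fact that a bounded martingale makes few large moves.

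\subsection{General Permutations}
We cover general strings by subsequences of words from a dictionary learned from $X$. A common subsequence gains little from symbols that the two strings assign to different words. There are only constantly many long words, and the short words are grouped so that they contribute little on average. Both parts then reduce to the previous case. The grouping uses the observation that two alignments with one string induce an alignment with each other, which is also central in~\cite{CDK21}. To make the error proportional to the distance, we discard regions in which few symbols are displaced, in the spirit of the splitters of Saks and Seshadhri~\cite{SS17}.

\subsection{A Constant Factor with Fast Queries}
For Theorem~\ref{thm:constant} we embed $\sqrt{d_U}$ into Euclidean space with constant \emph{average} distortion. The coordinates measure local disorder, as in monotonicity testing~\cite{EKK00}, but only on sets of symbols where the data are nearly sorted. The passage from average embeddings to search follows~\cite{ANN18,KNT21,AC21}.

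\section{Preliminaries}

\paragraph{Strings.}
No string in this paper repeats a symbol. In set expressions a string stands for its set of symbols, and $y|_H$ is the restriction of $y$ to the symbols in $H$. We write $\LCS$ for the length of a longest common subsequence. On $\mathcal S_L$ we have $d_U=L-\LCS$, which is computable in time $O(L\log L)$~\cite{AD99}. Since $n\le L!$, factors of $\log n$ can be absorbed into $L^{O(1)}$.

\paragraph{Dense Intervals.}
Intervals consist of integers, and the \emph{components} of a finite set are its maximal intervals. Let $m$ be a finitely supported measure on $\mathbb Z$; a set is identified with its counting measure. An interval $I$ is \emph{$c$-dense} if $m(I)\ge c|I|$. Let $U_c(m)$ be the union of all $c$-dense intervals.

\begin{fact}\label{fact:dense}
Each component $J$ of $U_c(m)$ satisfies $c|J|/2\le m(J)\le2c|J|$. If the union is taken only over subintervals of an interval $J_0$, then the lower bound still holds, and the upper bound holds unless $J=J_0$.
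\end{fact}
\begin{proof}
A minimal cover of $J$ by dense intervals covers each point at most twice, which gives the lower bound. Extending $J$ by one point gives an interval that is not dense, so $m(J)<c(|J|+1)$.
\end{proof}

\subsection{Tame Arrays}
Fix a list $X$ of data points, possibly with repetitions. In expectations, $x$ is uniform in $X$. An object is \emph{public} if it is computed from $X$ and random coins. It is \emph{data-side} if it is determined by $x$ and public objects, \emph{query-side} if it is determined by the query $q$ and public objects, and \emph{private} if it is one of the two.

In Sections~3--6, a \emph{constant} may depend on accuracy parameters but not on $n$, $L$ or $X$, and \emph{bounded} means bounded by a constant. Public objects must have size $L^{O(1)}$. Public and data-side objects must be computable in time $(nL)^{O(1)}$, and query-side objects in time $L^{O(1)}$, with constant exponents. Each of our constructions incurs polynomial overhead, and we nest only constantly many of them.

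An \emph{array} is a function $F(q,x)\in\mathbb R^V$ with a public index set $V$. It is a \emph{scalar} if $|V|=1$. Products of arrays are entrywise. The norms $\|F\|_1$ and $\|F\|_2$ refer to the uniform probability measure on $V$. For a partition $\Pi$ of $V$, the operator $P_\Pi$ replaces each entry by the mean of its block.

\begin{defi}
An array is \emph{simple of cost $B$} if it has the form $\sum_j w_j\,a_j(x)\,b_j(q)$ with $L^{O(1)}$ terms. Here the weights $w_j\ge0$ are public and sum to at most $B$, the $a_j\in\{0,1\}^V$ are data-side, and the $b_j\in[-1,1]^V$ are query-side.

An array $F$ is \emph{tame} if, for every constant $\eta>0$, one can use fresh coins to construct a simple array $\widetilde F$ and a simple scalar $e$, both of constant cost, such that:
\begin{enumerate}
\item $\|F(q,x)-\widetilde F(q,x)\|_1\le e(q,x)$ for all $q$, all $x\in X$ and all outcomes of the coins;
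\item for every $q$, the expectation of $e(q,x)$ over $x$ and the coins is at most $\eta$.
\end{enumerate}
\end{defi}

Tameness is thus a property of a construction that applies to all instances. If $F$ depends on earlier coins, the definition must hold for each of their outcomes, with the same cost bounds.

\begin{lemma}[Closure Properties]\label{lem:closure}\leavevmode
\begin{enumerate}
\item[(a)] Bounded private arrays are tame.
\item[(b)] A public linear combination of $L^{O(1)}$ tame arrays with common cost bounds is tame if the absolute values of its coefficients have bounded sum. The mean of the entries of a tame array is tame. Publicly reordering, restricting or zero-padding the index set preserves tameness if its size changes by at most a constant factor.
\item[(c)] A fixed locally Lipschitz function, applied entrywise to constantly many bounded tame arrays, gives a tame array.
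\item[(d)] Suppose that for every $\eta>0$ one can randomly construct a tame array $G$ and a tame scalar $e$ such that $\|F-G\|_1\le e$ always, and $\E e\le\eta$ for every $q$. Then $F$ is tame.
\item[(e)] If $A(x)$ and $B(q)$ are private subsets of a public universe, each of size at most $N$, then $|A\cap B|/N$ is tame.
\end{enumerate}
\end{lemma}
\begin{proof}
For (a), a bounded query-side array is simple. A data-side array, rounded to multiples of $\eta$, is a constant plus $\eta$ times a sum of indicators of level sets. Part (b) follows from the triangle inequality.

For (c), let $\varphi$ have $k$ arguments. By clipping them, assume that $\varphi$ is globally $\Lambda$-Lipschitz in each. Approximate the arrays to accuracy $\eta/(2k\Lambda)$ with errors $e_i$ and cost $B$. Choose a polynomial that is within $\eta/2$ of $\varphi$ on $[-B,B]^k$ and apply it to the approximations. The result is simple, because sums and products of simple arrays are simple. Its error is at most $\eta/2+\Lambda\sum_ie_i$.

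For (d), approximate $G$ and $e$ by $\widetilde G$ and $\widetilde e$ with errors $e'$ and $e''$. Then $\|F-\widetilde G\|_1\le\widetilde e+e'+e''$, and the right side has mean at most $4\eta$.

For (e), take $4$-wise independent signs $s_v$ from a sample space of polynomial size. Put $\alpha=N^{-1/2}\sum_{v\in A}s_v$ and $\beta=N^{-1/2}\sum_{v\in B}s_v$. Then $\E_s\alpha\beta=|A\cap B|/N$. Both variables have second moment at most $1$ and fourth moment at most $3$. Clipping $\alpha$ to $[-M,M]$ changes it by at most $\alpha^2/M$, so clipping both changes $\E_s\alpha\beta$ by at most $2\sqrt3/M$. Now apply (a)--(d).
\end{proof}

We use (a)--(c) without further mention.

\section{Averaging over Private Intervals}\label{sec:avg}
The goal of this section is one more closure property.

\begin{lemma}[Averaging]\label{lem:avg}
If $F$ is a bounded tame array indexed by $[N]$ and $\cF$ is a private partition of $[N]$ into intervals, then $P_\cF F$ is tame.
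\end{lemma}

We begin with a single product and dyadic intervals.

\begin{lemma}\label{lem:dyadic}
Let $N$ be a power of two and $\cF$ a private partition of $[N]$ into dyadic intervals. If $a\in\{0,1\}^N$ is data-side and $b\in[-1,1]^N$ is query-side, then $P_\cF(ab)$ is tame.
\end{lemma}
\begin{proof}
Fix $\eta>0$. The constants $M$ and $T$ will be chosen at the end.

\emph{Atoms.} Draw $m$ uniformly from $\{0,\dots,M-1\}$ and independent uniform \emph{references} $x_1,\dots,x_m\in X$. Group the indices $u$ into \emph{atoms} according to the vector $(a(x_1)_u,\dots,a(x_m)_u)$. For a partition $\Pi$, let $R_\Pi$ average over the common refinement of $\Pi$ and the atoms. Set
\[
\Delta_\Pi=P_\Pi(ab)-P_\Pi(a\,R_\Pi b)=P_\Pi(ab)-P_\Pi(b\,R_\Pi a).
\]
The two expressions agree because both subtracted terms equal $P_\Pi(R_\Pi a\,R_\Pi b)$. For every $q$, and every $\Pi$ chosen independently of $x$, $m$ and the references,
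\begin{equation}\label{eq:reg}
\E\|\Delta_\Pi\|_1\le M^{-1/2}.
\end{equation}
Indeed, let $R'_\Pi$ be the operator obtained by using $x$ as one more reference. Then $a$ is constant on its cells, so $\Delta_\Pi=P_\Pi(a(R'_\Pi b-R_\Pi b))$. Hence $\|\Delta_\Pi\|_2^2\le\|R'_\Pi b\|_2^2-\|R_\Pi b\|_2^2$. The expectations of the right side telescope over $m$, which gives $\E\|\Delta_\Pi\|_2^2\le1/M$.

If $\Pi$ is a public dyadic partition, then $P_\Pi(ab)$ is simple. It is the mean, over $s\in[N]$, of the array that copies the entry of $ab$ at offset $s\bmod|I|$ in each block $I$ to all of $I$. For the same reason $\Delta_\Pi$ is simple.

\emph{Bands.} Below we declare certain dyadic intervals, including all singletons, to be \emph{bottoms}. The choice is public and does not depend on $m$ or the references. The root $[N]$ and the children of bottoms are \emph{tops}. The dyadic intervals containing an index $u$, listed from the root down, split into \emph{bands} $1,2,\dots$, each running from a top to the first bottom at or below it. Let $\Pi_t^+$ consist of the tops, and $\Pi_t^-$ of the bottoms, with band number $t$. Complete both to partitions by singletons. Each of $\Pi_1^+,\Pi_1^-,\Pi_2^+,\dots$ refines its predecessor. Write $R_t^\pm=R_{\Pi_t^\pm}$ and $\Delta_t=\Delta_{\Pi_t^-}$.

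\emph{The estimate.} Put $(c,d)=(a,b)$ if $\cF$ is data-side, and $(c,d)=(b,a)$ if it is query-side. On a block $I\in\cF$ with band number $t$, define
\[
G=\begin{cases}
0&\text{if }t>T,\\
P_{\Pi_t^-}(ab)&\text{if $t\le T$ and $I$ is a bottom},\\
P_\cF(c\,R_t^+d)&\text{otherwise.}
\end{cases}
\]
Let $\zeta$ be the indicator array of the first case, and $\chi_t$ that of the third case with band number $t$. The indicators of all cases are private. In the third case $I$ lies in a single top $J\in\Pi_t^+$, so on $I$
\[
P_\cF(c\,R_t^+d)=\sum_{\text{atoms }A}P_\cF(c\,1_A)\cdot(\text{mean of $d$ on }A\cap J),
\]
where the mean over an empty set is $0$. Each factor is a private array, so $G$ is tame.

In the second case $G$ is exact. In the third, $I$ is a union of bottoms with band number $t$, and so $P_\cF(ab)-G=P_\cF(\Delta_t+c(R_t^-d-R_t^+d))$ on $I$. Therefore $\|P_\cF(ab)-G\|_1$ is at most the tame scalar
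\begin{equation}\label{eq:err}
e=\|\zeta\|_1+\sum_{t\le T}\|\chi_t\Delta_t\|_1+\sum_{t\le T}\|\chi_t(R_t^-d-R_t^+d)\|_1.
\end{equation}
By Lemma~\ref{lem:closure}(d), it remains to choose the bottoms so that $\E e\le3\eta$. We choose them from the root down.

\emph{Data-side $\cF$.} Fix $\gamma>0$. Declare a non-singleton $I$ a bottom if, with probability at least $\gamma$ over $x$, one of the intervals on the path from the current top down to $I$ is a block of $\cF$. For the different bands of one index these events are disjoint. So there are at most $T=1+\lceil1/\gamma\rceil$ bands, and $\zeta=0$. By the stopping rule, every entry of $\chi_t$ has mean less than $\gamma$ over $x$. The arrays $R_t^-b-R_t^+b$ do not depend on $x$. They are orthogonal martingale increments, so their squared norms sum to at most $1$. With \eqref{eq:reg} and Cauchy--Schwarz we get
\[
\E e\le TM^{-1/2}+\gamma\sqrt T.
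\]
This is at most $\eta$ if we first choose $\gamma$ small and then $M$ large.

\emph{Query-side $\cF$.} Let $M=\lceil\eta^{-2}\rceil$. The \emph{profile} $\pi_I$ of an interval $I$ is the distribution of $(a(x)_u,\text{atom of }u)$ for uniform $u\in I$. It is a vector with at most $2^M$ entries, which depends on $x$, $m$ and the references. Write $|\cdot|_1$ and $|\cdot|_2$ for unnormalized norms. Declare a non-singleton $I$ with current top $J$ a bottom if some child $I'$ has $\E|\pi_{I'}-\pi_J|_1>\eta$. This expectation is computed by enumerating all choices of $x$, $m$ and the references. Every interval of a band is then within $\eta$ of its top in this sense. We bound the three terms of~\eqref{eq:err} in turn.

For uniform $u$, the profiles of the blocks of $\Pi_1^+,\Pi_2^+,\dots$ containing $u$ form a martingale in the unit ball of the Hilbert space with squared norm $\E|\cdot|_2^2$. Its squared increments therefore have expected sum at most $1$. Given that $u$ lies in a certain non-singleton bottom, with probability at least $1/2$ the increment from the top of that band to the next top has squared norm above $\eta^22^{-M}$. So on average $u$ lies in at most $2^{M+1}\eta^{-2}$ non-singleton bottoms. For $T=\lceil2^{M+1}\eta^{-3}\rceil$, Markov's inequality gives $\|\zeta\|_1\le\eta$.

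The bottoms that make up the blocks of the third case are disjoint. They extend to a partition $\Pi$ that does not depend on $x$, $m$ or the references. The second term is at most $\|\Delta_\Pi\|_1$, so by~\eqref{eq:reg} its mean is at most $\eta$.

Finally, let $I$ be one of these bottoms and $J$ its top. Let $p_A$ be the mean of $a$ on $A\cap J$. The mean of $|R_t^-a-R_t^+a|$ on $I$ equals
\[
\sum_A\bigl|(1-p_A)\pi_I(1,A)-p_A\pi_I(0,A)\bigr|.
\]
Every summand vanishes when $\pi_I$ is replaced by $\pi_J$, so the sum is at most $|\pi_I-\pi_J|_1$. Hence the third term also has mean at most $\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:avg}]
Averaging is linear and does not increase $\|\cdot\|_1$. So Lemma~\ref{lem:dyadic} extends from $ab$ to simple arrays, and then to tame arrays. It remains to reduce to dyadic partitions.

Assume $|F|\le1$ and fix $\eta\in(0,1)$. Let $N'$ be the power of two in $[N/\eta,2N/\eta)$, and embed $[N]$ into $[2N']$ by a public uniform shift from $\{0,\dots,N'-1\}$. With probability at least $1-\eta$, a block $W\in\cF$ lies in a dyadic interval $\widehat W$ whose length is the power of two in $[|W|/\eta,2|W|/\eta)$. Discard the blocks for which this fails.

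Order the other blocks by decreasing $|\widehat W|$. The \emph{depth} of $W$ is the number of earlier blocks $W'$ with $\widehat W\subseteq\widehat{W'}$. Blocks of equal depth have disjoint intervals $\widehat W$. Since $\sum|\widehat W|\le2N/\eta$, the blocks of depth at least $2/\eta^2$ cover at most $\eta N$ points. Discard these too.

For each remaining depth $i$, let $S_i$ be the union of its blocks, and let $\mathcal G_i$ consist of their intervals $\widehat W$, completed by singletons. On a block $W$ of depth $i$,
\[
P_\cF F=(|\widehat W|/|W|)\,P_{\mathcal G_i}(1_{S_i}F).
\]
Thus $P_\cF F$ is tame once it is set to zero on the discarded blocks. The fraction of discarded points is private and has mean at most $2\eta$, so Lemma~\ref{lem:closure}(d) applies.
\end{proof}

\section{Bilinear Bounds for Longest Common Subsequences}
In this section $x$ and $q$ denote arbitrary data-side and query-side strings over a public alphabet, and $N\le L^{O(1)}$ is public. We prove the following.

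\begin{theorem}\label{thm:lcs}
If $x$ and $q$ have length at most $N$, then $\LCS(q,x)/N$ is tame.
\end{theorem}

\subsection{Strings with Few Increasing Subsequences}

\begin{lemma}\label{lem:few}
Let $K\ge2$ be a constant. If $x$ and $q$ are strings over $[N]$, each partitioned into at most $K$ increasing subsequences, then $\LCS(q,x)/N$ is tame.
\end{lemma}

Let $k=K^2$. Let $V$ consist of $k$ copies of $[N]$, called \emph{tracks} and indexed by $[K]^2$. \emph{Mark} the copy of $v$ in track $(\alpha,\beta)$ if $v$ belongs to subsequence $\alpha$ of $x$ and to subsequence $\beta$ of $q$. The indicator $\omega$ of the marked elements is simple, and each common symbol has exactly one marked copy.

We define a data-side linear order $<_x$ on $V$. In each track $(\alpha,\beta)$, take the elements that belong to subsequence $\alpha$ of $x$. Order all these elements by position in $x$, breaking ties by $\beta$. Insert the other elements so that every track is increasing. Define $<_q$ symmetrically.

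Then $\LCS(q,x)$ is the size of a longest chain of marked elements in the intersection of the two orders. Call $(u,v)$ an \emph{inversion} if $u<_xv$ and $v<_qu$. Antichains are exactly the sets that can be listed so that consecutive elements form inversions. An antichain has at most one element in each track.

\begin{lemma}[Spreading over Inversions]\label{lem:spread}
Let $S\ne S'$ be tracks and $T$ a positive integer constant. There are a set of \emph{tied} elements of $S$ and a nonnegative matrix $Y\in\mathbb R^{S\times S'}$, both depending on $(q,x)$, such that:
\begin{enumerate}
\item[(i)] The indicator of the tied elements is tame. For every $q$, their expected number is at most $N/T$.
\item[(ii)] $Y$ is supported on inversions, and its row and column sums are at most $1$.
\item[(iii)] $Y$ and $Y^\top$ map bounded tame arrays to tame arrays.
\item[(iv)] If $(u_1,v_1),\dots,(u_m,v_m)\in S\times S'$ are disjoint inversions and no $u_i$ is tied, then $\sum_{i,j}Y(u_i,v_j)\ge m^2/(384T^3N)$.
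\end{enumerate}
\end{lemma}
\begin{proof}
For $u\in S$, let $f(u)$ and $g(u)$ count the elements of $S'$ that precede $u$ in $<_x$ and in $<_q$. Both functions are nondecreasing, and $(u,v)$ is an inversion exactly when $f(u)<v\le g(u)$. For $t\in[T]$, let $z_t(u)$ be the least $z$ with $\Pr_x[f(u)\le z]\ge t/T$. Each $z_t$ is public and nondecreasing.

Call $u$ tied if $f(u)$ and $g(u)$ lie in the same open real interval of $\mathbb R\setminus\{z_1(u),\dots,z_T(u)\}$. There are at most $T+1$ such intervals, and each contains $f(u)$ with probability at most $1/T$. This proves (i).

Define bipartite graphs
\[
\Gamma_t=\{(u,v):f(u)<v\le z_t(u)\},\qquad
\Gamma'_t=\{(u,v):z_t(u)<v\le g(u)\}.
\]
The first is data-side and the second is query-side. We construct a matrix $Y_t$ for $\Gamma_t$. The matrix $Y'_t$ for $\Gamma'_t$ is constructed in the same way, with the roles of the tracks exchanged.

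Merge the tracks into a public sequence of length $2N$ in which $u$ is preceded by exactly $z_t(u)$ elements of $S'$. In every edge $(u,v)$ of $\Gamma_t$, the element $v$ comes first. Call an interval of the sequence \emph{full} if every pair $(u,v)\in S\times S'$ in it with $v$ before $u$ is an edge. By monotonicity of $f$, the interval spanned by an edge is full.

Cut the sequence greedily, from left to right, into longest possible full intervals $J_1,J_2,\dots$. The span of an edge cannot contain some $J_i$ together with the next point, so it meets at most two of them. Every edge therefore lies in a block of one of the private partitions
\[
\cF_1=\{J_1\cup J_2,\ J_3\cup J_4,\dots\},\qquad\cF_2=\{J_1,\ J_2\cup J_3,\dots\}.
\]
For each block $W$ of each partition, add $1/(2|W|)$ to the entry of $Y_t$ at every edge inside $W$. The row and column sums are at most $1$.

We check that $Y_t$ preserves tameness. Let $|F|\le1$, and cut each block $W$ into $M$ consecutive pieces of size at most $\lceil|W|/M\rceil$. The neighbors of a vertex are consecutive in the other track. So at most two pieces contain both neighbors and non-neighbors from that track, and these pieces hold at most $2|W|/M$ neighbors. Ignoring them changes each entry of $Y_tF$ by at most $2/M$. What remains is a sum of $2M$ arrays of the form $\frac12\,c\,P_{\cF_i}(c'F)$ with private indicators $c,c'$. By Lemmas~\ref{lem:avg} and~\ref{lem:closure}(d), $Y_tF$ is tame. The same argument applies to $Y_t^\top$.

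Next take $m'$ disjoint edges of $\Gamma_t$, and assign each to a block containing it. Suppose $W=J_i\cup J_{i+1}$ receives $m_W$ edges. They fall into three classes: inside $J_i$, inside $J_{i+1}$, and crossing. Let $(u,v)$ and $(u',v')$ be in one class, with $v<v'$. In the first two classes $(u',v)$ is an edge, and in the third $(u,v')$ is an edge. So the endpoints of a class of size $s$ span at least $s^2/2$ edges, which gives at least $m_W^2/6$ edges in $W$. The blocks have total size $4N$. By Cauchy--Schwarz, the weight of $Y_t$ between the endpoints is at least
\begin{equation}\label{eq:ferrers}
\sum_W\frac{m_W^2}{12|W|}\ge\frac{m'^2}{48N}.
\end{equation}

Finally set
\[
Y(u,v)=\frac1{2T}\sum_{t=1}^T\Bigl(1[z_t(u)\le g(u)]\,Y_t(u,v)+1[f(u)\le z_t(u)]\,Y'_t(u,v)\Bigr).
\]
The indicators are private and restrict the support to inversions, so (ii) and (iii) hold. If $(u,v)$ is an inversion and $u$ is not tied, then $f(u)\le z_t(u)\le g(u)$ for some $t$. For this $t$, both indicators equal $1$ and $(u,v)\in\Gamma_t\cup\Gamma'_t$. Thus one of the $2T$ graphs receives $m'\ge m/(2T)$ of the inversions in (iv), and \eqref{eq:ferrers} gives the bound.
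\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:few}]
Fix $\eta>0$ with $1/\eta$ an integer. Apply Lemma~\ref{lem:spread} with $T=k^2/\eta$ to every ordered pair of tracks, and write $Y$ for each of the matrices. Unmark all tied elements. Their number divided by $N$ is tame and has mean at most $\eta$, and $\omega$ remains tame. Let $\OPT\le N$ be the size of a longest marked chain after this change. By Lemma~\ref{lem:closure}(d), it suffices to find a tame scalar that is always within $4k\eta$ of $\OPT/N$.

A \emph{pattern} is a list of distinct tracks $S_1,\dots,S_h$ with thresholds $\tau_i\in\{0,\eta,2\eta,\dots,1\}$ such that $\sum_i\tau_i\ge1+\eta$. The number $p$ of patterns is constant. Given an array $0\le r\le\omega$ and a pattern, give each tuple $(u_1,\dots,u_h)\in S_1\times\dots\times S_h$ the weight
\[
\prod_{i\le h}(r_{u_i}-\tau_i)_+\ \prod_{i<h}Y(u_i,u_{i+1}).
\]
Let $\mu(r)$ be the total weight over all patterns and tuples. Let $\ell(r)_v$ be the total weight of the tuples containing $v$, and write $|r|=\sum_vr_v$. By (ii), $0\le\ell(r)\le p$. The contribution of a pattern to $\ell(r)$ is obtained by alternating entrywise products with applications of $Y$ or $Y^\top$. So if $r$ is tame, then $\ell(r)$ and $\mu(r)/N$ are tame by (iii).

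Let $r^*$ be the indicator of a longest marked chain. A tuple of positive weight is an antichain on which $r$ sums to at least $1+\eta$ and $r^*$ sums to at most $1$. Hence
\begin{equation}\label{eq:gradient}
\sum_v\ell(r)_v(r_v-r^*_v)\ge\eta\,\mu(r).
\end{equation}

\begin{claim}\label{clm:feasible}
There is a constant $\kappa\in(0,1)$ such that $\mu(r)\le\kappa N$ implies $|r|\le\OPT+4k\eta N$.
\end{claim}
\begin{proof}
Partition the marked elements into $\OPT$ antichains, according to the length of the longest marked chain ending at each~\cite{Mir71}. Call an antichain \emph{heavy} if $r$ sums to more than $1+3k\eta$ on it. Each antichain has at most $k$ elements. So if $|r|>\OPT+4k\eta N$, then more than $\eta N$ antichains are heavy.

In a heavy antichain, drop the elements with $r_v<\eta$. To every other element assign as threshold the largest multiple of $\eta$ that is at most $r_v-\eta$. The thresholds sum to at least $1+k\eta$. Consequently some pattern has at least $\eta N/p$ disjoint tuples in which consecutive elements form inversions, no element is tied, and $r_{u_i}-\tau_i\ge\eta$ for all $i$.

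For this pattern define $g_h=(r-\tau_h)_+$ on $S_h$, and $g_i=(r-\tau_i)_+\,Yg_{i+1}$ on $S_i$. All our tuples have $g_h(u_h)\ge\eta$. Suppose that at least $2\beta N$ of them have $g_{i+1}(u_{i+1})\ge\rho$, and let $c=1/(384T^3)$. If $m$ of these have $(Yg_{i+1})(u_i)<c\beta\rho$, then (iv) gives $\rho cm^2/N\le c\beta\rho m$, so $m\le\beta N$. Thus at least $\beta N$ tuples have $g_i(u_i)\ge\eta c\beta\rho$. After fewer than $k$ such steps, we conclude that $\mu(r)\ge\sum_ug_1(u)>\kappa N$ for a constant $\kappa>0$.
\end{proof}

Let $\sigma=\eta^2\kappa$ and $\gamma=\sigma/(p^2k)$. A \emph{step} replaces $r$ by $r-\gamma d$, clipped entrywise to $[0,\omega]$, where either $d=-\mathbf 1$ or $d=\ell(r)$. Let $\mathcal R$ contain the array obtained from $\omega$ by each sequence of at most $1/(\gamma\sigma)$ steps. This is a constant number of tame arrays, so
\[
G=\frac1N\max_{r\in\mathcal R}\bigl(|r|-\mu(r)/\kappa\bigr)
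\]
is tame. Since $|r|\le N$, Claim~\ref{clm:feasible} gives $G\le\OPT/N+4k\eta$.

For the lower bound, fix $(q,x)$ and choose steps as follows. If $|r|<\OPT-\eta N$, use $d=-\mathbf 1$. Otherwise, if $\mu(r)>\eta\kappa N$, use $d=\ell(r)$. Otherwise stop. In either kind of step $\sum_vd_v(r_v-r_v^*)\ge\sigma N$, using \eqref{eq:gradient} for the second, and $\sum_vd_v^2\le p^2kN$. Clipping does not increase the distance to $r^*$. So $\sum_v(r_v-r_v^*)^2$ decreases by at least $2\gamma\sigma N-\gamma^2p^2kN=\gamma\sigma N$. It is at most $N$ initially, so we stop at some $r\in\mathcal R$. This $r$ shows that $G\ge\OPT/N-2\eta$.
\end{proof}

\subsection{General Strings}

To \emph{peel} a string $y$ by a word $W$ at threshold $\lambda>0$, repeatedly delete from $y$ a longest common subsequence of $y$ and $W$, as long as its length exceeds $\lambda$. Ties are broken by a fixed rule. At most $|W|/\lambda$ subsequences are removed, and afterwards $\LCS(y,W)\le\lambda$.

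\begin{proof}[Proof of Theorem~\ref{thm:lcs}]
Fix $\eta\in(0,1)$. Let $\theta=\eta^4$ and $R=\lceil1/(\theta\eta)\rceil$. Take an integer $h>16/(\eta^3\theta)^2$, and let $\sigma=\eta/(4h)$.

\emph{Building the dictionary.} We maintain a \emph{residual} $x^\circ$ of each data string, initially $x$ itself. A nonempty word $w$ is \emph{popular} if $\E_x\LCS(x^\circ,w)\ge\theta|w|$. We also maintain a \emph{pool}, initially empty, of popular words with pairwise disjoint sets of symbols. To \emph{commit} a word $W$ at scale $s$, draw $j\in[R]$ uniformly and peel all residuals by $W$ at threshold $\theta s2^{-j}$. Apply the following rules for as long as possible.
\begin{enumerate}
\item If a one-letter word is popular and its symbol does not occur in the pool, add it to the pool.
\item If a word $W$ in the pool has length at least $\sigma N$, remove it and commit it at scale $|W|$. Call it \emph{long}.
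\item If $h$ words in the pool have lengths in $[s,2s)$ for a power of two $s$, remove them and let $W$ be their concatenation. For each $j\in[R]$, simulate peeling by $W$ at threshold $\theta s2^{-j}$. Let $m_j$ be the mean number of removed symbols, and let $H_j$ be the set of symbols removed with probability at least $\eta$. If some $j$ and some residual $y^\circ$ satisfy
\[
\E_x\LCS(x^\circ,y^\circ|_{H_j})\ge\eta^3m_j,
\]
add one such word $y^\circ|_{H_j}$ to the pool. Otherwise commit $W$ at scale $s$, and call it \emph{composite}.
\end{enumerate}

In Rules 2 and 3, peeling brings $\E_x\LCS(x^\circ,w)$ from at least $\theta|w|$ down to at most $\theta|w|/2$ for each constituent $w$ of $W$. So it removes at least $\theta|W|/2$ symbols on average. Hence the committed words always have total length at most $2N/\theta$. A commit does not affect the other words in the pool, since they use other symbols.

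In Rule 3 we have $|H_j|\le m_j/\eta$, so an added word is popular. Its length is at least $\eta^3m_j\ge\eta^3\theta hs/2>2s\sqrt h$. Thus every move other than a commit increases the sum of the squared lengths in the pool, and the process ends after polynomially many moves.

\emph{The bounds.} Let $W_1,W_2,\dots$ be the committed words and $\lambda_1,\lambda_2,\dots$ their thresholds. Peel the query by these words, in this order and at these thresholds. For $y\in\{q,x\}$, let $y_i$ be the restriction of $y$ to the symbols removed by $W_i$. Let $K_i(y)\le K:=\lceil2h2^R/\theta\rceil$ be the number of subsequences removed. Rename each symbol of $y_i$ by the position of its occurrence in $W_i$ within the concatenation $W_1W_2\cdots$.

Let $y_{\rm long}$ consist of the symbols removed by long words, in their order in $y$. It is a union of at most $2K/(\theta\sigma)$ increasing subsequences. Let $y_{\rm comp}$ be the concatenation of the $y_i$ for composite $W_i$, in order of $i$. It is a union of at most $K$ increasing subsequences. We claim that
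\begin{equation}\label{eq:sandwich}
0\le\LCS(q,x)-\LCS(q_{\rm long},x_{\rm long})
\le\LCS(q_{\rm comp},x_{\rm comp})+|x^\circ\cap q|+\sum_i\lambda_i\bigl(K_i(x)+K_i(q)\bigr),
\end{equation}
where $x^\circ$ is the final residual.

The first inequality is clear. For the second, classify the symbols of a common subsequence by the first word $W_i$ that removes them from either string. Symbols that are never removed lie in $x^\circ\cap q$. Symbols that $W_i$ removes from both strings are counted by the long or the composite term. Now consider the symbols that $W_i$ removes only from $x$. Those in any one of the $K_i(x)$ removed subsequences form a common subsequence of $W_i$ and the peeled query, so there are at most $\lambda_i$ of them. The remaining case is symmetric. This proves~\eqref{eq:sandwich}.

After division by $N$, the long and composite terms are tame by Lemma~\ref{lem:few}, and the intersection is tame by Lemma~\ref{lem:closure}(e). Each sum $\sum_i\lambda_iK_i(y)$ is private and at most $N$. By Lemma~\ref{lem:closure}(d), it remains to show that the right side of~\eqref{eq:sandwich} has mean $O(\eta N)$ for every $q$, with an absolute constant.

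\emph{The composite term.} Fix the coins and a composite word $W_i$. Let $H$ and $m$ be the quantities of Rule 3 for the chosen $j$, and let $x^\circ$ be the residual just before this commit. Let $C_x$ be a longest common subsequence of $x^\circ$ and $q_i|_H$, and put $p_v=\Pr_x[v\in C_x]$. For two data strings $x$ and $y$, the set $C_x\cap C_y$ is a common subsequence of $x^\circ$ and $y^\circ|_H$. Since Rule 3 added no word, $\sum_vp_v^2<\eta^3m$. By Cauchy--Schwarz and $|H|\le m/\eta$, we get $\sum_vp_v\le\eta m$. A symbol outside $H$ lies in $x_i$ with probability less than $\eta$. Hence
\[
\E_x\LCS(q_i,x_i)\le\eta\,\E_x|x_i|+\eta|q_i|.
\]
The composite term is the sum of these $\LCS$ values, so its mean is at most $2\eta N$.

\emph{The residual term.} The final pool has fewer than $h$ words at each scale, all shorter than $\sigma N$. So it contains at most $4h\sigma N=\eta N$ symbols. By Rule 1, any other symbol lies in $x^\circ$ with probability less than $\theta$. Thus $\E_x|x^\circ\cap q|\le2\eta N$.

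\emph{The last term.} Fix $y\in\{q,x\}$ and condition on the history before the threshold of $W_i$ is drawn. Peeling without a threshold would remove subsequences of total length at most $|W_i|$. A subsequence of length $l$ is removed only at thresholds below $l$, and the possible thresholds below $l$ sum to at most $2l$. So the conditional mean of $\lambda_iK_i(y)$ is at most $2|W_i|/R$. Summing over $i$ and both strings gives at most $8N/(\theta R)\le8\eta N$.
\end{proof}

\section{Center and Nearest Neighbors in the Ulam Metric}
We now prove Theorems~\ref{thm:center} and~\ref{thm:ann}. The first step is to make the error proportional to the distance rather than the length.

\subsection{Bilinear Bounds for the Ulam Distance}

\begin{theorem}[Structure Theorem]\label{thm:structure}
Let $z\in\mathcal S_L$ and $1\le D\le O(L)$ be public. If all data points and all queries are within Ulam distance $D$ of $z$, then $d_U(q,x)/D$ is tame.
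\end{theorem}
\begin{proof}
Rename the symbols so that $z$ is the identity. For each permutation $y$, fix a longest increasing subsequence, its \emph{backbone}. At most $D$ symbols are outside it, and we call them \emph{displaced}. Put $\loc_y(v)=v$ on the backbone. For displaced $v$, let $\loc_y(v)$ be the last backbone symbol before $v$ in $y$, or $0$ if there is none. Locations are nondecreasing along $y$, and a backbone symbol is the first symbol with its location. The measure $m_y$ places one unit at $v$ and one at $\loc_y(v)$ for every displaced $v$. Its total mass is at most $2D$.

Let $Z$ be the intersection of the backbones of $q$ and $x$. For an interval $J$, let $y[J]$ be the substring of symbols with location in $J$, and put
\[
\gain(J)=\LCS(q[J],x[J])-|Z\cap J|\ge0.
\]
Common subsequences from disjoint intervals can be concatenated, with the symbols of $Z$ in between. So the gain of an interval is at least the total gain of any disjoint subintervals. Moreover,
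\begin{equation}\label{eq:gain}
\gain(J)\le\min\{m_x(J),m_q(J)\}.
\end{equation}
To see this, take a common subsequence of $q[J]$ and $x[J]$. Delete the symbols that are displaced in $x$; each has $\loc_x$ in $J$. What remains is increasing and has values in $J$, so it could replace the part of the backbone of $q$ in $J$. It is therefore no longer than that part, which consists of $Z\cap J$ and symbols of $J$ displaced in $x$. This gives $\gain(J)\le m_x(J)$, and the other bound is symmetric.

Let $m=m_x+m_q$, and let $\mathcal J$ be the set of components of $U_{1/3}(m)$. We next show that
\begin{equation}\label{eq:local}
\LCS(q,x)=|Z|+\sum_{J\in\mathcal J}\gain(J).
\end{equation}
Only the upper bound needs proof. Let $C$ be a longest common subsequence. The \emph{span} of $v\in C\setminus Z$ is the interval with endpoints $\loc_x(v)$ and $\loc_q(v)$. Let $I$ be a component of the union of the spans, and suppose it contains $p\ge1$ spans, counted with multiplicity. A symbol of $C\cap Z$ in the span of $v$ must be its left endpoint, since otherwise $x$ and $q$ would order it differently relative to $v$. So at most $2p$ symbols of $C$ are located in $I$. They could be replaced by $Z\cap I$, so $|Z\cap I|\le2p$. Allowing for the point $0$,
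\[
|I|\le2p+1+|(I\cap[L])\setminus Z|\le3m(I).
\]
Thus every span lies in a member of $\mathcal J$, and \eqref{eq:local} follows.

Let $N_y=U_{1/12}(m_y)$. By Fact~\ref{fact:dense}, $|N_y|\le48D$, and each $J\in\mathcal J$ satisfies $|J|/6\le m(J)\le|J|$. In particular $\sum_{J\in\mathcal J}|J|\le24D$. We claim that
\begin{equation}\label{eq:overlap}
\gain(J)\le|J\cap N_x\cap N_q|\qquad(J\in\mathcal J).
\end{equation}
By symmetry assume $m_q(J)\ge|J|/12$, so that $J\subseteq N_q$. If $J\subseteq N_x$, then $m_x(J)\le|J|=|J\cap N_x|$. Otherwise apply Fact~\ref{fact:dense} to the subintervals of $J$ that are $1/12$-dense for $m_x$. Their union lies in $N_x$ and carries all of $m_x(J)$, so again $m_x(J)\le|J\cap N_x|$. Now \eqref{eq:gain} gives \eqref{eq:overlap}.

Fix $\eta\in(0,1)$ and define the public sets
\[
H=\{u:\Pr\nolimits_x[u\in N_x]\ge\eta\},\qquad W=U_\eta(H).
\]
Then $|H|\le48D/\eta$ and $|W|\le96D/\eta^2$. Let $G$ be the total gain of the components of $W$. The members of $\mathcal J$ inside $W$ have total gain at most $G$. Every other member has $|J\cap H|<\eta|J|$. By \eqref{eq:local} and \eqref{eq:overlap},
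\[
0\le(L-|Z|-G)-d_U(q,x)\le|(N_x\setminus H)\cap N_q|+24\eta D.
\]
The right side has mean at most $72\eta D$, and after division by $D$ it is tame by Lemma~\ref{lem:closure}(e).

It remains to see that $(L-|Z|-G)/D$ is tame. The set $[L]\setminus Z$ is the union of two private sets of size at most $D$. So $(L-|Z|)/D$ and $|Z\cap W|/D$ are tame by inclusion--exclusion. Let $y^W$ be the concatenation of the strings $y[I]$ over the components $I$ of $W$, with each symbol tagged by $I$. Its length is at most $|W|+D$, and $G=\LCS(q^W,x^W)-|Z\cap W|$. Theorem~\ref{thm:lcs} shows that $G/D$ is tame, and Lemma~\ref{lem:closure}(d) completes the proof.
\end{proof}

\subsection{The Data Structure}
Fix $\eps\in(0,1/2]$ and one of the two objectives, nearest or furthest. Let $x^*$ be an optimal answer to $q$, and let $d^*=d_U(q,x^*)$. A point is \emph{good} if its distance to $q$ is within a factor $1+\eps$ of $d^*$.

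\begin{lemma}\label{lem:score}
One can randomly construct a simple scalar $s$ of constant cost such that, for every $q\in\mathcal S_L$, either at least half of $X$ is good or
\[
\E_{\rm coins}\bigl[s(q,x^*)-\E_xs(q,x)\bigr]\ge\eps/16.
\]
\end{lemma}
\begin{proof}
A tame scalar has the simple bounds $\widetilde F-e$ and $\widetilde F+e$, whose expected gap is as small as we wish. The definition of $s$ may distinguish cases according to $q$, since query-side indicators can be absorbed into the $b_j$.

\emph{Furthest neighbor.} Take any $z\in X$ and let $D=\max_xd_U(z,x)$. Then $d^*\ge D/2$. If $d_U(q,z)\ge3D/\eps$, every point is good. Otherwise apply Theorem~\ref{thm:structure} with radius $3D/\eps$ to obtain a simple $s\ge d_U/D$ with expected excess at most $\eps/16$. A point that is not good has distance at most $d^*-\eps D/4$. If at least half of the points are not good, then $\E_xd_U(q,x)\le d^*-\eps D/8$, and the claim follows.

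\emph{Nearest neighbor.} Among the closed balls that are centered at a data point and contain more than half of $X$, take one of least radius $D$. Let $z$ be its center and $X_0$ its set of data points. Suppose first that $d_U(q,z)\ge3D/\eps$. If $x^*\in X_0$, then all of $X_0$ is good. If not, then $s=1[x\notin X_0]$ has the required property.

Now suppose that $d_U(q,z)<3D/\eps$. Let $X_1$ consist of the data points within distance $7D/\eps$ of $z$; it contains $x^*$. Define $\widehat d(x)=d_U(q,x)/D$ on $X_1$, and $\widehat d(x)=4/\eps$ elsewhere. Then $\widehat d\ge d^*/D$ everywhere, and $\widehat d\ge d^*/D+1$ outside $X_1$. Theorem~\ref{thm:structure}, applied to $X_1$, gives a simple $s$ on $X$ with $-s\le\widehat d$ and expected gap at most $\eps/16$.

Assume that fewer than half of the points are good. It suffices to show that at least half have $\widehat d\ge d^*/D+\eps/4$. If $d^*\ge D/4$, this holds for every point that is not good. If $d^*<D/4$, it holds for every point at distance at least $D$ from $x^*$. By minimality of $D$, these make up at least half of $X$.
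\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ann}]
We first build a structure for a list $X$ of $m$ points, where $m$ is a power of two. Write the scalar of Lemma~\ref{lem:score} as $s=\sum_jw_ja_jb_j$. By adding a zero term, assume that the weights sum to exactly the constant $B\ge1$. Draw $j$ with probability $w_j/B$, and let $f(x)=a_j(x)-\E_{x'}a_j(x')$.

Choose exactly half of $X$ so that each $x$ is chosen with probability $(1+f(x))/2$. To do so, lay segments of these lengths end to end along $[0,m/2)$, and choose those hit by a uniform translate of $\mathbb Z$. The query independently moves to the chosen half with probability $(1+b_j(q))/2$, and to the other half otherwise. Given $s$, it reaches the half containing $x^*$ with probability
\[
\frac12+\frac1{2B}\bigl(s(q,x^*)-\E_xs(q,x)\bigr).
\]
Unless half of $X$ is good, the overall probability is at least $1/2+\gamma$, where $\gamma=\eps/(32B)$.

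Recurse on both halves with fresh coins, down to single points. A query follows one path and computes its distance to one uniformly random point of each node on the path. Note that $x^*$ is optimal in every node containing it. By induction on the height, the query sees a good point with probability at least
\[
\tfrac12(\tfrac12+\gamma)^{\log_2m}=\tfrac12m^{-1+\delta_0},\qquad\delta_0=\log_2(1+2\gamma).
\]
With $O(m^{1-\delta_0}\log n)$ independent trees, it succeeds with high probability. For a constant $C\ge1$, the preprocessing time is $O((mL)^C)$ and the query time is $O(m^{1-\delta_0}L^C)$.

Now let $m$ be the largest power of two that is at most $n^{\eps/C}$. If $L^C\le m^{\delta_0/2}$, split the input into groups of size $m$, padding the last group by repetitions. Build the structure for each group, query all groups, and return the best point seen. Preprocessing takes time $O(nm^C)=O(n^{1+\eps})$, and a query takes time $O(nm^{-\delta_0/2})$. Otherwise $L=\Omega(n^{\delta_1})$ for a constant $\delta_1>0$, and a linear scan takes time $O(nL\log L)=O(n^{1-\eps\delta_1/2}L^{1+\eps})$.
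\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:center}]
Query a furthest neighbor of every input point $y$. This gives a value between $\rho(y)/(1+\eps)$ and $\rho(y)$, where $\rho(y)=\max_xd_U(y,x)$. The point with the smallest value is a $(1+\eps)$-approximate discrete center, and the largest value approximates the diameter. For the closest pair, number the points in binary. For each bit position, store the points with bit $0$ and query a nearest neighbor of each point with bit $1$. Some position separates the closest pair. The extra factor $\log n$ is absorbed by decreasing $\delta$.
\end{proof}

\section{Constant-Factor Near Neighbors in the Ulam Metric}
This section proves Theorem~\ref{thm:constant}. All constants here are absolute, and $|\cdot|_2$ is the Euclidean norm.

\begin{lemma}[Average Embedding]\label{lem:embed}
Given $X\subseteq\mathcal S_L$, one can construct in polynomial time a map $\varphi:\mathcal S_L\to\mathbb R^L$, with description size and evaluation time $L^{O(1)}$, such that
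\[
|\varphi(y)-\varphi(y')|_2^2=O(d_U(y,y'))\quad\text{for all }y,y'\in\mathcal S_L,
\]
and $\E|\varphi(x)-\varphi(x')|_2^2=\Omega(\E\,d_U(x,x'))$ for independent uniform $x,x'\in X$.
\end{lemma}
\begin{proof}
Let $\theta=2^{-13}$. A pair of symbols is \emph{uncertain} if each of its two orders has probability at least $\theta$. Take a maximal matching $\mathcal M$ of uncertain pairs. On the unmatched symbols the majority order is transitive, because the three relations of a cycle would hold together with probability at least $1-3\theta>0$. The words ``increasing'' and ``interval'' now refer to this order.

For a set $T$ of unmatched symbols, let $\df_y(T)$ be the least number of deletions that makes $y|_T$ increasing, and let $\df(T)=\E_x\df_x(T)$. These quantities are superadditive over disjoint sets. Repeatedly remove an inclusion-minimal nonempty interval $T$ of the remaining symbols with $\df(T)\ge\theta|T|$. The removed sets and the final remainder are the \emph{parts}. We regard each part as an interval of integers.

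Every interval $I$ of a part satisfies
\begin{equation}\label{eq:sparse}
\df(I)\le2\theta|I|.
\end{equation}
This is immediate unless $I$ is a whole removed part. In that case delete its last symbol, which is out of order with some other symbol of $I$ with probability at most $\theta|I|$, and use minimality. Also, deleting the matched symbols and the removed parts, and making the remainder increasing in both strings, shows that
\begin{equation}\label{eq:total}
\E\,d_U(x,x')\le2|\mathcal M|+\theta^{-1}\sum_{\text{parts }T}\df(T).
\end{equation}

The map $\varphi$ has one $0/1$ coordinate for the order of each pair in $\mathcal M$. For each symbol $v$ in a part $T$, it has the coordinate
\[
\varphi_v(y)=\max\{\df_y(I)/|I|:\ I\text{ an interval of }T\text{ containing }v\}.
\]
Suppose $y$ and $y'$ agree after deleting a set $E$ of $d_U(y,y')$ symbols. At most $|E|$ pair coordinates differ, and $|\varphi_v(y)-\varphi_v(y')|\le\max_{I\ni v}|E\cap I|/|I|$. The Hardy--Littlewood maximal operator is bounded on $\ell_2(\mathbb Z)$~\cite{HL30}, so the squares of these maxima sum to $O(|E\cap T|)$ over $v\in T$. This proves the upper bound.

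Each pair in $\mathcal M$ contributes at least $\theta$ to $\E|\varphi(x)-\varphi(x')|_2^2$. By \eqref{eq:total}, it remains to show that each part $T$ contributes $\Omega(\df(T))$. Given $x$, let $B$ be a longest increasing subsequence of $x|_T$ and let $E=T\setminus B$. Let $\mathcal I_x$ be the set of components of the union of the intervals of $T$ that are $1/4$-dense for $E$. They cover $E$, and we claim that each $I\in\mathcal I_x$ satisfies
\begin{equation}\label{eq:witness}
\df_x(I)=|E\cap I|\ge|I|/8.
\end{equation}
The inequality is Fact~\ref{fact:dense}. The equality is clear if $I=T$. Otherwise let $P$ be a longest increasing subsequence of $x|_I$. If $I$ has a left neighbor in $T$, then every nonempty prefix $I'$ of $I$ has $|E\cap I'|<(|I'|+1)/4\le|I'|/2$. So $P$ contains a symbol of $B$. Without shortening $P$, we may replace its portion before the first such symbol by the earlier symbols of $B\cap I$. Do the same on the right if $I$ has a right neighbor. Now $P\cup(B\setminus I)$ is increasing, so $|P|\le|B\cap I|$. This proves~\eqref{eq:witness}.

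Since $\df_x(I)\le|E\cap I|$ for all intervals, Fact~\ref{fact:dense} shows that at most $32\df_x(T)$ symbols have $\varphi_v(x)\ge1/16$. Hence
\[
S=\{v\in T:\Pr\nolimits_x[\varphi_v(x)\ge1/16]>1/2\}
\]
has size at most $64\df(T)$. Let $\widehat S$ be the union of the intervals of $T$ that are $1/2$-dense for $S$. Its size is at most $256\df(T)$. Apply superadditivity and \eqref{eq:sparse} to the components of $\widehat S$. By \eqref{eq:witness}, the members of $\mathcal I_x$ inside $\widehat S$ have expected total length at most $16\theta|\widehat S|\le\df(T)/2$.

The other members therefore have expected total length at least $\df(T)/2$, and each has at least half of its points outside $S$. So $\sum_{v\in T\setminus S}\Pr_x[\varphi_v(x)\ge1/8]\ge\df(T)/4$. Finally, every $v\in T\setminus S$ satisfies $\E(\varphi_v(x)-\varphi_v(x'))^2\ge\Pr_x[\varphi_v(x)\ge1/8]/256$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:constant}]
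Let $R=Cr/\eps^2$ for a large constant $C$, and let $d_U(q,x^*)\le r$. We build a random tree. At a node with point set $X$, define $z$, $D$ and $X_0$ as in the nearest neighbor case of Lemma~\ref{lem:score}. If $D\le R$, the query tests $z$ and continues in $X\setminus X_0$. Should $x^*$ lie in $X_0$, then $z$ is within distance $R+r$ of $q$.

If $D>R$, let $\varphi$ be the map of Lemma~\ref{lem:embed} for the set $X_1$ of data points within distance $2D$ of $z$. Let $\overline\varphi(y)$ be the projection of $(\varphi(y)-\varphi(z))/\sqrt D$ onto a ball around the origin. Its radius is a constant, chosen so that the images of $X_1$ do not move. Put
\[
\psi(y)=\bigl(\overline\varphi(y),\ \min\{d_U(y,z)/D,2\},\ 1\bigr).
\]
Then $|\psi|_2=O(1)$ and $|\psi(q)-\psi(x^*)|_2=O(\sqrt{r/R})$. Moreover, $\E|\psi(x)-\psi(x')|_2^2=\Omega(1)$ over $X$. If $|X_1|<3|X|/4$, this is due to the middle coordinate. Otherwise, by minimality of $D$, the mean distance in $X_1$ is at least $D/4$, and Lemma~\ref{lem:embed} applies.

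A random hyperplane through the origin separates two vectors with probability proportional to their angle~\cite{Cha02}. For bounded vectors with last coordinate $1$, the angle is within a constant factor of their distance. So in expectation the hyperplane separates a constant fraction of the pairs of $\psi(X)$. With constant probability it therefore leaves a constant fraction of the points on each side. Resample until this happens, and recurse on both sides. The query moves to the side of $\psi(q)$, and loses $x^*$ with probability $O(\sqrt{r/R})=O(\eps/\sqrt C)$.

The tree has depth $O(\log n)$ and $O(n)$ nodes, each of size $L^{O(1)}$. For large enough $C$, it finds a point within distance $R+r$ with probability at least $n^{-\eps}$. We use $O(n^\eps\log n)$ independent trees.
\end{proof}

\end{document}
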